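# Sharp convergence rates in nonconvex mean field control

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the value of the $N$-agent cooperative control problem converges to the mean field value when the costs are regular but not convex. For costs of class $C^2$ in the measure, the optimal global rate is $(\log N)/N$ in every dimension. For costs that are Lipschitz and semiconcave in $H^{-s}$, it is $N^{-(2s+2)/(2s+d+4)}$. The best previous rate for regular costs was $N^{-1/2}$, which was conjectured to be optimal. We also find the optimal rate without semiconcavity. As a special case we prove Munoz's conjecture that the rate for Wasserstein-Lipschitz costs in dimension one is exactly $N^{-4/7}$. No uniqueness or stability of optimizers is assumed.

## 1. Introduction

Mean field control replaces $N$ cooperating agents by a continuum. In their work on the deterministic maximum principle, Averboukh and Khlopin [1] point to finite-agent approximation as the question on which the consistency of the theory rests. Without noise, an $N$-agent trajectory is itself an admissible mean field trajectory. With independent noises it is not, and estimating the error becomes difficult. We do this by applying the costate equation of the maximum principle to each realization of the particle system.

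### 1.1 Setting

Let $\mathcal P$ be the set of probability measures on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and let $m_{\mathbf x}=\frac1N\sum_i\delta_{x^i}$. As in [8, 13], we always assume that $H\in C^2(\mathbb T^d\times\mathbb R^d)$ and
$$C_0^{-1}I\le D^2_{pp}H\le C_0I,\qquad |D_xH(x,p)|\le C_0(1+|p|).\tag{H}$$
Put $L(x,a)=\sup_p\{-a\cdot p-H(x,p)\}$. Given $F,G:\mathcal P\to\mathbb R$, define
$$V^N(t_0,\mathbf x)=\inf_\alpha\mathbb E\Big[\int_{t_0}^T\Big(\frac1N\sum_iL(X^i_t,\alpha^i_t)+F(\mu_t)\Big)dt+G(\mu_T)\Big].$$
Here $dX^i_t=\alpha^i_tdt+\sqrt2\,dW^i_t$, $X^i_{t_0}=x^i$ and $\mu_t=m_{\mathbf X_t}$. The $W^i$ are independent Brownian motions. The controls are square integrable and progressively measurable for the joint filtration. By truncation, bounded controls give the same infimum.

The mean field value is
$$U(t_0,m_0)=\inf_{(m,a)}\Big[\int_{t_0}^T\Big(\int L(x,a(t,x))\,dm_t+F(m_t)\Big)dt+G(m_T)\Big],$$
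where $\partial_tm=\Delta m-\operatorname{div}(am)$, $m_{t_0}=m_0$ and $a\in L^2(dm_t\,dt)$. We study
$$\mathcal D_N(t,\mathbf x)=U(t,m_{\mathbf x})-V^N(t,\mathbf x),\qquad \mathcal E_N=\sup_{t,\mathbf x}|\mathcal D_N(t,\mathbf x)|,\qquad N\ge2.$$

### 1.2 Previous results

- If $U$ is smooth, for instance for smooth convex costs, then $\mathcal E_N=O(1/N)$; see [10].
- Without convexity, the first algebraic rate is due to Cardaliaguet, Daudin, Jackson and Souganidis [3].
- Daudin, Delarue and Jackson [8] proved $-C/N\le\mathcal D_N\le CN^{-1/2}$ for costs that are Lipschitz and semiconcave in $H^{-s}$, $s>d/2+2$. They conjectured that this rate is optimal. To our knowledge it is the best previous global bound in general dimension, even for $C^\infty$ data.
- Cardaliaguet, Jackson, Mimikos-Stamatopoulos and Souganidis [4] obtained the rate $1/N$ locally in the open dense set where the optimizer is unique and stable.
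- For $W_1$-Lipschitz costs, Munoz [13], improving [5, 8], proved the optimal rates $N^{-1/d}$ for $d\ge3$ and $\sqrt{(\log N)/N}$ for $d=2$. For $d=1$ he proved $\mathcal E_N\le CN^{-4/7}(\log N)^{1/7}$, showed that $4/7$ is optimal, and conjectured that the logarithm can be removed.

The evidence for $N^{-1/2}$ came from vanishing viscosity. It gives a true obstruction if $H=0$ is allowed [5], but (H) excludes that case. In finite dimensions, Chaintron and Daudin [6] showed that the vanishing viscosity rate for uniformly convex Hamiltonians is $\varepsilon\log(1/\varepsilon)$; see also Cirant and Goffi [7]. The mean field problem was left open in [6].

### 1.3 New results

A continuous function $F'$ on $\mathcal P\times\mathbb T^d$ is a *derivative* of $F$ if
$$F(m')-F(m)=\int_0^1\!\!\int F'(m+r(m'-m),x)\,(m'-m)(dx)\,dr.$$
We say $F$ is *of class $C^2$* if, in addition, each $F'(\cdot,x)$ has a derivative $F''(m,x,y)$, jointly continuous in all three variables.

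**Theorem 1.** *If $F,G$ are $W_1$-Lipschitz and of class $C^2$, then*
$$-\frac CN\le\mathcal D_N\le C\,\frac{\log N}{N}.$$

Let $(e_j)_{j\ge0}$ be the real trigonometric orthonormal basis, with $-\Delta e_j=\kappa_je_j$ and $0=\kappa_0<\kappa_1\le\cdots$. Write $\phi_j=\int\phi e_j\,dx$ and $\|\phi\|_s^2=\phi_0^2+\sum_{j\ge1}\kappa_j^s\phi_j^2$. The dual norm is $\|\cdot\|_{-s}$. We call $F$ *semiconcave* in $H^{-s}$ if $F-\frac A2\|\cdot\|_{-s}^2$ is concave on $\mathcal P$ for some $A>0$. Set
$$\gamma=\frac{2s+2}{2s+d+4}.$$
Then $\gamma>1/2$ when $s>d/2$, and $\gamma\to1$ as $s\to\infty$.

**Theorem 2.** *Let $s>d/2+1$ and $H\in C^{\lceil s\rceil+1}$. If $F,G$ are Lipschitz and semiconcave in $H^{-s}$, then*
$$-C/N\le\mathcal D_N\le CN^{-\gamma}.$$

To treat costs that are only Lipschitz, define
$$\mathsf d_s(m,m')=\sup\Big\{\int\phi\,d(m-m'):\ \|\phi\|_s\le1,\ \|D\phi\|_\infty\le1\Big\}.$$
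This is equivalent to the $H^{-s}$ distance if $s>d/2+1$, and equals $W_1$ if $s=d=1$.

**Theorem 3.** *Let $s>d/2$, $s\ge1$ and $H\in C^{\lceil s\rceil+1}$. If $F,G$ are $\mathsf d_s$-Lipschitz, then*
$$\mathcal E_N\le Cr_N,\qquad r_N=\begin{cases}N^{-\gamma},&s<d+1,\\ ((\log N)/N)^{2/3},&s=d+1,\\ N^{-2/3},&s>d+1.\end{cases}$$

**Theorem 4.** *All these rates are optimal. For each of Theorems 1–3 and all admissible $d,s,T$, there are costs $F,G$ independent of $N$, with $H=|p|^2/2$, for which $\mathcal E_N$ is at least a positive multiple of the stated rate for all large $N$.*

Theorem 2 disproves the conjectured optimality of $N^{-1/2}$. The case $s=d=1$ of Theorem 3 is Munoz's conjecture, under exactly his hypotheses. We do not treat common noise or degenerate diffusion.

**Method and credit.** Convex duality bounds $\mathcal D_N$ by a supremum of martingales, each penalized by its own quadratic variation. The penalty comes from the uniform convexity of $H$, and it is what allows rates faster than $N^{-1/2}$. Such "offset" processes appear in online regression [14].

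For Theorem 1 we reduce the supremum to polynomially many terms, in the spirit of covering arguments for mean field free energies. For Theorems 2 and 3 we use a Gaussian mixture, as in PAC-Bayesian bounds. The reverse inequality in Theorem 3 uses a small-ball estimate, related in spirit to [9, 12]. Comparison realization by realization, and the use of a Gibbs law to coordinate particles, appear in a different form in [13].

## 2. Pathwise duality

We take $t_0=0$. This loses nothing, since all constants in Sections 2–5 depend on the horizon only through an upper bound for it. They never depend on $N$, on $\mathbf x$ or on the control.

### 2.1 Linear costs

Let $\mathcal M=C([0,T];\mathcal P)$ and $\Phi(m)=\int_0^TF(m_t)dt+G(m_T)$. Fix $m_0\in\mathcal P$. Let $I(m)$ be the least value of $\iint L(x,a)\,dm_tdt$ among drifts producing the flow $m$ from $m_0$, with $I(m)=\infty$ if there is none. It is standard that this minimum is attained, and that $I$ is convex with compact sublevel sets. Thus $U=\min(I+\Phi)$.

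A *price* is a pair $w=(f,g)$ with
$$|w|^2:=\int_0^T\|f_t\|_{W^{1,\infty}}^2dt+\|g\|_{W^{1,\infty}}^2<\infty.$$
Write $\langle w,m\rangle=\iint f\,dm_tdt+\int g\,dm_T$. The equation
$$-\partial_tu-\Delta u+H(x,Du)=f,\qquad u(T)=g\tag{2.1}$$
has a unique mild solution $u^w$ with bounded gradient. The gradient is continuous for $t<T$, and $\|Du^w\|_\infty\le C_R$ when $|w|\le R$. This is the usual maximum principle estimate for $Du$, using (H) and Gronwall's lemma. Itô's formula applies to $u^w$, and $u^w$ can be used as a test function in the Fokker–Planck equation: mollify in $x$ and use dominated convergence.

Put $\mathsf B(x,a,q)=L(x,a)+a\cdot q+H(x,q)$ and $c_0=1/(2C_0)$. If $a=-D_pH(x,p)$, then $\mathsf B$ is the Taylor remainder of $H(x,\cdot)$ at $p$. Hence
$$c_0|p-q|^2\le\mathsf B(x,a,q)\le\tfrac12C_0^3\,|a+D_pH(x,q)|^2.\tag{2.2}$$
Testing the Fokker–Planck equation with $u^w$ gives
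$$\iint L(x,a)\,dm_tdt+\langle w,m\rangle=\int u^w(0)\,dm_0+\iint\mathsf B(x,a,Du^w)\,dm_tdt.$$
Therefore
$$\ell(w):=\min_m\{I(m)+\langle w,m\rangle\}=\int u^w(0)\,dm_0.\tag{2.3}$$
The unique minimizer is the flow $m^w$ with the bounded drift $a^w=-D_pH(x,Du^w)$.

### 2.2 The basic inequality

Now let $m_0=m_{\mathbf x}$ and fix a bounded control $\alpha$. Put $\mathcal C=\frac1N\sum_i\int_0^TL(X^i,\alpha^i)dt$. For each price $w$, Itô's formula gives, almost surely,
$$\mathcal C+\langle w,\mu\rangle-\ell(w)=\frac1N\sum_i\int_0^T\Big[\mathsf B\big(X^i,\alpha^i,Du^w(t,X^i)\big)dt+\sqrt2\,Du^w(t,X^i)\cdot dW^i\Big].\tag{2.4}$$
Define $p^i$ by $\alpha^i=-D_pH(X^i,p^i)$. For a function $u(t,x)$, set
$$M(u)=\sum_i\int_0^T(p^i-Du(t,X^i))\cdot dW^i,\qquad Q(u)=\sum_i\int_0^T|p^i-Du(t,X^i)|^2dt,$$
and $S(u)=\sqrt2M(u)-c_0Q(u)$. By (2.2) and (2.4),
$$\ell(w)-\langle w,\mu\rangle\le\widetilde{\mathcal C}+\frac1NS(u^w)\quad\text{a.s.}\tag{2.5}$$
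Here $\widetilde{\mathcal C}=\mathcal C-\frac{\sqrt2}N\sum_i\int p^i\cdot dW^i$ does not depend on $w$, and $\mathbb E[\widetilde{\mathcal C}+\Phi(\mu)]$ is the cost of $\alpha$.

### 2.3 Sobolev coordinates

For $s>d/2$, let $\mathcal H=L^2(0,T;H^s)\times H^s$, with dual norm $\|\cdot\|_*$. The set $\mathcal M$ is bounded in $\mathcal H^*$. Let $(\psi_l)_{l\ge0}$ be the orthonormal cosine basis of $L^2(0,T)$. Enumerate as $(w_k)_{k\ge1}$ the following orthonormal prices, where $j\ge1$ and $l\ge0$, and give them weights $\rho_k$:
$$w_k=(\kappa_j^{-s/2}\psi_le_j,\,0),\quad\rho_k=\frac{\kappa_j^{1-s}}{(\kappa_j+l)^2};\qquad\qquad w_k=(0,\,\kappa_j^{-s/2}e_j),\quad\rho_k=\kappa_j^{-s}.$$
Then $\|m-m'\|_*^2=\sum_k\langle w_k,m-m'\rangle^2$ on $\mathcal M$, and $\sum_k\rho_k\le C\sum_{j\ge1}\kappa_j^{-s}<\infty$.

Write $\mathbb E^w$ for expectation when the particles are independent, each with feedback drift $a^w$. Strong solutions exist by Veretennikov's theorem. By linearity, $\mathbb E^w\mu=m^w$ and $\mathbb E^w\mathcal C=I(m^w)$.

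**Lemma 2.1.** *Let $|w|\le R$. There are deterministic functions $v_k$ with $\int_0^T\|Dv_k(t)\|_\infty^2dt\le C_R\rho_k$ such that, for these independent particles,*
$$\langle w_k,\delta_{X^i}\rangle-\mathbb E^w\langle w_k,\delta_{X^i}\rangle=\sqrt2\int_0^TDv_k(t,X^i)\cdot dW^i.$$

*Proof.* For $w_k=(f,g)$, solve $-\partial_tv_k-\Delta v_k-a^w\cdot Dv_k=f$ with $v_k(T)=g$. Itô's formula gives the identity.

Let $v_k^0$ solve the same equation without drift. It is explicit, and it satisfies the required bound because $\|De_j\|_\infty^2\le2\kappa_j$ and
$$\Big|\int_t^Te^{-\kappa_j(r-t)}\psi_l(r)dr\Big|\le\frac{2\sqrt{2/T}}{(\kappa_j^2+(\pi l/T)^2)^{1/2}}.$$
By Duhamel's formula,
$$\|Dv_k(t)\|_\infty\le\|Dv_k^0(t)\|_\infty+C_R\int_t^T(r-t)^{-1/2}\|Dv_k(r)\|_\infty dr.$$
Multiply by $e^{\beta t}$ and take $L^2(0,T)$ norms. For large $\beta$, Young's convolution inequality lets us absorb the last term. ∎

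### 2.4 Lipschitz costs

Assume the hypotheses of Theorem 3, which also hold in Theorem 2. The set
$$\mathcal B_R=\{w:|w|\le R,\ \|w\|_{\mathcal H}\le R\}$$
is convex and weakly compact in $\mathcal H$. For $w\in\mathcal B_R$, the gradient bound and Moser's composition estimate give $\|H(\cdot,Du^w)\|_s\le C_R(1+\|u^w\|_{s+1})$. The $H^s$ energy estimate for (2.1) then yields
$$\sup_t\|u^w(t)\|_s^2+\int_0^T\big(\|u^w\|_{s+1}^2+\|H(\cdot,Du^w)\|_s^2\big)dt\le C_R.\tag{2.6}$$
For $R$ large, the Lipschitz assumption gives
$$\Phi(m)-\Phi(m')\le\max_{w\in\mathcal B_R}\langle w,m-m'\rangle\qquad(m,m'\in\mathcal M).\tag{2.7}$$
For convex continuous $\Psi:\mathcal H\to\mathbb R$, the minimax theorem gives
$$\inf_m\max_{w\in\mathcal B_R}\{I(m)+\langle w,m\rangle-\Psi(w)\}=\max_{w\in\mathcal B_R}\{\ell(w)-\Psi(w)\}.\tag{2.8}$$
Indeed, the expression in braces is convex in $m\in\{I<\infty\}$, and concave and weakly upper semicontinuous in $w$.

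This implies a maximum principle:

**(MP)** *Every minimizer $\bar m$ of $I+\Phi$ equals $m^w$ for some $w\in\mathcal B_R$.*

To see this, take $\Psi(w)=\langle w,\bar m\rangle$. By (2.7), the left side of (2.8) is at least $I(\bar m)$. So $\ell(w)\ge I(\bar m)+\langle w,\bar m\rangle$ for some $w\in\mathcal B_R$, and uniqueness in (2.3) gives $\bar m=m^w$.

## 3. Proof of Theorem 1

For $\Psi$ of class $C^2$, write
$$\operatorname{Rem}_\Psi(m',m)=\Psi(m')-\Psi(m)-\int\Psi'(m,\cdot)\,d(m'-m).$$
The first estimate below is a standard leave-one-out bound. For quadratic $\Psi$, estimates like the second appear in [11].

**Lemma 3.1.** *Let $\|\Psi''\|_\infty\le1$. Let $Y^1,\dots,Y^N$ be independent points of $\mathbb T^d$, with empirical measure $\nu$, and put $\bar\nu=\mathbb E\nu$. For a universal constant $c_1>0$,*
$$|\mathbb E\Psi(\nu)-\Psi(\bar\nu)|\le2/N,\qquad \mathbb E\exp\big(c_1N|\operatorname{Rem}_\Psi(\nu,\bar\nu)|\big)\le2.$$

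*Proof.* Let $\nu^{(i)}$ be obtained by replacing $Y^i$ with an independent copy $\widetilde Y^i$. Put $\nu_r=\bar\nu+r(\nu-\bar\nu)$, and define $\nu_r^{(i)}$ likewise. Exchanging $Y^i$ and $\widetilde Y^i$ gives
$$\mathbb E\int\Psi'(\nu_r,\cdot)\,d(\nu-\bar\nu)=\frac1N\sum_i\mathbb E\big[\Psi'(\nu_r,Y^i)-\Psi'(\nu_r^{(i)},Y^i)\big].$$
Each $\Psi'(\cdot,x)$ is 1-Lipschitz for the total variation norm, so the right side has modulus at most $2/N$. Integrating in $r$ proves the first estimate.

For the second, subtract an affine function so that $\Psi(\bar\nu)=0$ and $\Psi'(\bar\nu,\cdot)=0$. We use Rio's inequality [15]: martingale differences satisfy $\|\sum d_i\|_p^2\le(p-1)\sum\|d_i\|_p^2$ for $p\ge2$. Applied to the Doob martingale of $Z=Z(Y^1,\dots,Y^N)$, it gives
$$\|Z-\mathbb EZ\|_p^2\le p\sum_i\|Z-Z^{(i)}\|_p^2.\tag{3.1}$$

Let $\Gamma(m;x,y)=\Psi'(m,x)-\Psi'(m,y)$. For $0<t\le1$,
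$$\big|\Psi((1-t)m+t\delta_x)-\Psi((1-t)m+t\delta_y)-t\,\Gamma(m;x,y)\big|\le4t^2.$$
Apply the first estimate to the first two terms, viewed as functions of $m$. With $t=N^{-1/2}$ we obtain
$$|\mathbb E\Gamma(\nu;x,y)|\le8t+\frac4{Nt}=12N^{-1/2}.$$
Resampling one point changes $\Gamma(\nu;x,y)$ by at most $4/N$. Hence (3.1) gives $\|\Gamma(\nu;x,y)\|_p\le C\sqrt{p/N}$, uniformly in $x,y$.

Let $\hat\nu$ be obtained from $\nu$ by replacing $Y^i$ with a third independent copy. Then
$$\big|N(\Psi(\nu)-\Psi(\nu^{(i)}))-\Gamma(\hat\nu;Y^i,\widetilde Y^i)\big|\le4/N.$$
The measure $\hat\nu$ has the law of $\nu$ and is independent of $(Y^i,\widetilde Y^i)$. So $\|N(\Psi(\nu)-\Psi(\nu^{(i)}))\|_p\le C\sqrt{p/N}$. By (3.1) and the first estimate, $\|N\Psi(\nu)\|_p\le Cp$ for all $p\ge2$. Expanding the exponential finishes the proof. ∎

We turn to the theorem. The functions $F'(m,\cdot)$ and $G'(m,\cdot)$ are uniformly bounded and uniformly Lipschitz. Thus $\Phi'(m)=(F'(m_t,\cdot),G'(m_T,\cdot))$ is a price, with $|\Phi'(m)|\le C$.

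If $\bar m$ minimizes $I+\Phi$, convexity of $I$ and differentiation along segments show that it minimizes $I+\langle w,\cdot\rangle$ for $w=\Phi'(\bar m)$. So $\bar m=m^w$. Independent particles and Lemma 3.1 give
$$V^N\le I(\bar m)+\mathbb E^w\Phi(\mu)\le U+C/N.$$
It remains to bound $U-V^N$ from above.

**Step 1: splitting the costs.** Fix an auxiliary $s>d/2+1$, and put $\tau=2C_0^3$. For a smooth mollifier $\vartheta$, write
$$F_1(m)=F(\vartheta*m),\qquad F_2=F-F_1,$$
and split $G$ in the same way. The second derivatives are uniformly continuous, so we can fix $\vartheta$ such that
$$\|F_2''\|_\infty,\ \|G_2''\|_\infty\le\frac{c_1}{2\tau(1+T)}.\tag{3.2}$$
Convolution with $\vartheta$ maps $H^{-s}$ boundedly into $L^1$. Hence, for some $A>0$,
$$\operatorname{Rem}_{F_1}(m',m),\ \operatorname{Rem}_{G_1}(m',m)\ge-\tfrac A2\|m'-m\|_{-s}^2.\tag{3.3}$$

**Step 2: polynomially many costates.** Let $n$ be an integer to be chosen, and put $\Pi m=(\langle w_k,m\rangle)_{k\le n}$. The set $\Pi\mathcal M\subset\mathbb R^n$ lies in a ball whose radius does not depend on $n$. Choose an $N^{-1/2}$-net $\Theta\subset\Pi\mathcal M$ with $\log|\Theta|\le Cn\log N$.

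For $\theta\in\Theta$, let $m^\theta$ minimize $I+\Phi^\theta$, where
$$\Phi^\theta(m)=\Phi(m)+\tfrac A2|\Pi m-\theta|^2.$$
As above, $m^\theta=m^{w^\theta}$ with
$$w^\theta=\Phi'(m^\theta)+A\sum_{k\le n}(\Pi m^\theta-\theta)_k\,w_k.$$
By orthonormality and the embedding $H^s\subset W^{1,\infty}$, we have $|w^\theta|\le R$ with $R$ independent of $n$, $N$ and $\theta$.

The quadratic penalty cancels the first $n$ coordinates of the error in (3.3). Therefore
$$\Phi^\theta(\mu)\ge\Phi^\theta(m^\theta)+\langle w^\theta,\mu-m^\theta\rangle-\mathcal R_\theta,$$
where
$$\mathcal R_\theta=\frac A2\sum_{k>n}\langle w_k,\mu-m^\theta\rangle^2+\int_0^T|\operatorname{Rem}_{F_2}(\mu_t,m^\theta_t)|\,dt+|\operatorname{Rem}_{G_2}(\mu_T,m^\theta_T)|.$$
Since $U\le I(m^\theta)+\Phi^\theta(m^\theta)$, it follows that
$$U\le\ell(w^\theta)-\langle w^\theta,\mu\rangle+\Phi^\theta(\mu)+\mathcal R_\theta.$$
For each realization, choose $\theta$ nearest to $\Pi\mu$. By (2.5),
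$$U\le\widetilde{\mathcal C}+\Phi(\mu)+\frac A{2N}+\frac1N\max_{\theta\in\Theta}\big[S(u^{w^\theta})+N\mathcal R_\theta\big]\quad\text{a.s.}\tag{3.4}$$

**Step 3: the remainder for independent particles.** We choose $n$, independently of $N$, so that
$$\mathbb E^{w^\theta}\exp(\tau N\mathcal R_\theta)\le2\qquad\text{for all }\theta.\tag{3.5}$$
By Lemma 2.1, $Y=(\langle w_k,\mu-m^\theta\rangle)_{k>n}$ is the terminal value of an $\ell^2$-valued martingale starting at zero. The rate of its quadratic variation is bounded by a deterministic function, whose integral is at most
$$\sigma^2=\frac{2C_R}N\sum_{k>n}\rho_k.$$
Itô's formula and induction give $\mathbb E|Y|^{2p}\le(2p-1)!!\,\sigma^{2p}$ for integers $p\ge1$. Thus $\mathbb E\exp(|Y|^2/4\sigma^2)\le\sqrt2$.

Since $\sum\rho_k<\infty$, we can fix $n$ so that $4\tau AN\sigma^2\le1$. The first term of $2\tau N\mathcal R_\theta$ then has exponential moment at most $2$. So does the sum of its other two terms, by (3.2), Lemma 3.1 and Jensen's inequality for the probability measure $(dt+\delta_T)/(1+T)$. Cauchy–Schwarz gives (3.5).

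**Step 4: transfer to the controlled particles.** Put $b^i=(a^{w^\theta}(t,X^i)-\alpha^i)/\sqrt2$ and
$$M'=\sum_i\int_0^T b^i\cdot dW^i,\qquad Q'=\sum_i\int_0^T|b^i|^2dt.$$
Write $M,Q$ for $M(u^{w^\theta}),Q(u^{w^\theta})$. By (H), $Q'\le C_0^2Q/2$, that is, $Q'/\tau\le c_0Q/2$. Hence
$$S(u^{w^\theta})+N\mathcal R_\theta\le\frac2{c_0}\Big[\frac{c_0}{\sqrt2}M-\frac{c_0^2}4Q\Big]+\frac1\tau\Big[-M'-\frac{Q'}2\Big]+\frac1\tau\Big[\tau N\mathcal R_\theta+M'-\frac{Q'}2\Big].$$
The exponentials of the first two brackets have mean one. Under the density $e^{M'-Q'/2}$ the particles are independent with drift $a^{w^\theta}$, by Girsanov's theorem and weak uniqueness. So (3.5) shows that the exponential of the third bracket has mean at most $2$.

If $\mathbb Ee^{Z_\theta}\le2$ for all $\theta$, then $\mathbb E\max_\theta Z_\theta\le\log(2|\Theta|)$. The maximum in (3.4) therefore has expectation at most $C\log N$. Take expectations in (3.4), then the infimum over $\alpha$. ∎

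## 4. Upper bounds on $\mathcal D_N$ in Theorems 2 and 3

We now bound the supremum of $S(u^w)$ over an infinite-dimensional family. For $K\ge1$, put
$$\lambda=NK^{-2s-2},\qquad\mathcal L=\{j\ge1:\kappa_j\le K^2\}.$$
We have $|\mathcal L|\le CK^d$ and $\sum_{\kappa_j>K^2}\kappa_j^{-s}\le CK^{d-2s}$.

**Proposition 4.1.** *Let $\mathcal W\subset\mathcal B_R$ be countable. Let $\hat f$ be a bounded progressively measurable $H^s$-valued process, and let $\Lambda_j\ge\kappa_j$ for $j\in\mathcal L$. Then*
$$\mathbb E\sup_{w=(f,g)\in\mathcal W}\Big[S(u^w)-C_1N\sum_{j\in\mathcal L}\frac{\kappa_j}{\Lambda_j^2}\int_0^T|f_j-\hat f_j|^2dt\Big]\le C\mathcal N,$$
*where*
$$\mathcal N=\lambda+K^{d+2}+\sum_{j\in\mathcal L}(\Lambda_j+\log N).$$
*The constants $C_1,C$ depend only on $R,H,s,d,T$.*

*Proof.* By monotone convergence we may assume that $\mathcal W$ is finite. Fix a large integer $n$. Call the indices in $\mathcal L$ *low*, and the other indices in $\{1,\dots,n\}$ *high*.

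**Step 1: a Gaussian field.** On an independent probability space, with expectation $\mathbb E'$, we define $\xi=\sum_{j=1}^n\xi_j(t)e_j$. All the Brownian motions $B_j$ and Gaussian variables used to define it are independent.

For low $j$, put
$$q_j=\frac{\Lambda_j^2}{N\kappa_j}\ge\frac1N,\qquad\sigma_j^2=\frac{q_j}{2\Lambda_j}\ge\frac1{2N},$$
and let $\xi_j$ be the stationary Ornstein–Uhlenbeck process
$$d\xi_j=-\Lambda_j\xi_jdt+\sqrt{q_j}\,dB_j,\qquad\xi_j(0)\sim\mathsf N(0,\sigma_j^2).$$
For high $j$, put $q_j=\kappa_j^{-s}/\lambda$ and
$$\xi_j(t)=\sqrt{q_j}\Big(e^{-\kappa_j(T-t)}Z_j+\int_t^Te^{-\kappa_j(r-t)}dB_j(r)\Big),\qquad Z_j\sim\mathsf N(0,1).$$
Computing variances gives
$$N\sum_{j=1}^n\kappa_j\int_0^T\mathbb E'\xi_j^2\,dt\le\frac T2\sum_{\rm low}\Lambda_j+\frac{1+T}2N\sum_{\rm high}q_j\le C\mathcal N.\tag{4.1}$$

**Step 2: a mixture of exponential martingales.** Choose a bounded Lipschitz function $\widetilde H$ that agrees with $H$ on the range of $(x,Du^w)$ for all $w\in\mathcal B_R$. Put $h_j(v)=\int\widetilde H(x,Dv)e_j\,dx$. By Bessel's inequality,
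$$\sum_j|h_j(v)-h_j(v')|^2\le C\|Dv-Dv'\|_{L^2}^2.\tag{4.2}$$
For low $j$, define
$$\beta_j(t,v)=q_j^{-1/2}\big[(\Lambda_j+\kappa_j)v_j+h_j(v)-\hat f_j(t)\big].$$
This is the Girsanov drift that makes the low modes follow (2.1) forward in time, with source $\hat f$. Let $\pi_j$ be the density of $\mathsf N(0,1+\sigma_j^2)$ with respect to $\mathsf N(0,\sigma_j^2)$. Set
$$\Xi(\xi)=e^{c_0S(\xi)}\prod_{\rm low}\pi_j(\xi_j(0))\exp\Big(\int_0^T\beta_j(t,\xi_t)\,dB_j-\frac12\int_0^T\beta_j(t,\xi_t)^2dt\Big).$$

Include the low initial values and the entire paths of the high modes in the initial $\sigma$-field. The $W^i$ and the low $B_j$ remain independent Brownian motions. Also $c_0S=\eta M-\frac12\eta^2Q$ with $\eta=\sqrt2c_0$. So $\Xi$ is the terminal value of a nonnegative local martingale whose initial value has mean one. For $\mathcal Z=\mathbb E'\Xi(\xi)$ we get $\mathbb E\mathcal Z\le1$, and hence
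$$\mathbb E\log\mathcal Z\le0.\tag{4.3}$$

**Step 3: shifting the field.** Fix $w=(f,g)\in\mathcal W$. Put $u=\sum_{j=1}^nu^w_je_j$ and $\phi=f-H(\cdot,Du^w)$, so that
$$-\dot u_j+\kappa_ju_j=\phi_j,\qquad u_j(T)=g_j.$$
The shift $\xi\mapsto\xi+u$ is produced by deterministic Cameron–Martin shifts:

- For low $j$, shift $\xi_j(0)$ by $u_j(0)$ and $dB_j$ by $\delta_jdt$, where $\delta_j=q_j^{-1/2}(\dot u_j+\Lambda_ju_j)$.
- For high $j$, shift $Z_j$ by $q_j^{-1/2}g_j$ and $dB_j$ by $q_j^{-1/2}\phi_jdt$.

These shifts preserve null sets, so the stochastic integrals in $\Xi$ transform by substitution. The Cameron–Martin formula and Jensen's inequality give, almost surely,
$$\log\mathcal Z\ge\mathbb E'\log\Xi(\xi+u)-\frac12\sum_{\rm low}\Big(\frac{u_j(0)^2}{\sigma_j^2}+\int_0^T\delta_j^2\Big)-\frac12\sum_{\rm high}\frac1{q_j}\Big(g_j^2+\int_0^T\phi_j^2\Big).$$
We estimate the four contributions to the right side.

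*(a) The term $S$.* The functional $M$ is affine, and $\xi$ is centred and independent of the particles. So $\mathbb E'M(u+\xi)=M(u)$. Since $\|De_j\|_\infty^2\le2\kappa_j$, (4.1) gives $\mathbb E'Q(u+\xi)\le Q(u)+C\mathcal N$. Thus $\mathbb E'S(u+\xi)\ge S(u)-C\mathcal N$.

*(b) High modes.* By (2.6), the last sum is at most $\lambda(\|g\|_s^2+\int\|\phi\|_s^2dt)\le C\lambda$.

*(c) Low initial values.* Direct computation gives
$$\mathbb E'\log\pi_j(\xi_j(0)+u_j(0))-\frac{u_j(0)^2}{2\sigma_j^2}\ge-\frac12\log(1+2N)-\frac12u_j(0)^2.$$
By (2.6), the sum over low $j$ is at least $-C\mathcal N$.

*(d) Low drifts.* The Itô integrals against $B_j$ have $\mathbb E'$-mean zero. The remaining terms combine to
$$-\frac12\sum_{\rm low}\mathbb E'\int_0^T\big(\beta_j(t,\xi+u)-\delta_j\big)^2dt.$$
By the equation for $u_j$,
$$\sqrt{q_j}\,\big(\beta_j(t,\xi+u)-\delta_j\big)=(\Lambda_j+\kappa_j)\xi_j+\big[h_j(u+\xi)-h_j(u^w)\big]+(f_j-\hat f_j).$$
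For the first term, $(\Lambda_j+\kappa_j)^2\sigma_j^2/q_j\le2\Lambda_j$. For the second, use $q_j^{-1}\le N$, (4.2) and (4.1). So (d) contributes at least
$$-C\mathcal N-CN\int_0^T\|Du-Du^w\|_{L^2}^2dt-\frac32\sum_{\rm low}\frac1{q_j}\int_0^T|f_j-\hat f_j|^2dt.$$

**Step 4: conclusion.** Almost surely, for all $w\in\mathcal W$,
$$c_0S(u)-\frac32\sum_{\rm low}\frac1{q_j}\int_0^T|f_j-\hat f_j|^2dt\le\log\mathcal Z+C\mathcal N+CN\int_0^T\|Du-Du^w\|_{L^2}^2dt.$$
The variable $\mathcal Z$ does not depend on $w$. Take the maximum over $\mathcal W$, then expectations, and use (4.3).

Finally let $n\to\infty$. By (2.6), $Du\to Du^w$ in $L^2(0,T;H^s)$, and hence in $L^2(0,T;C(\mathbb T^d))$. So $S(u)\to S(u^w)$ in $L^1(\mathbb P)$, and the last term vanishes. ∎

In both applications, $\mathcal W$ is a countable $\mathcal H$-dense subset of $\mathcal B_R$. This suffices because $\ell$ is Lipschitz for the norm of $\mathcal H$.

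### 4.1 Upper bound in Theorem 2

The concave Lipschitz function $F-\frac A2\|\cdot\|_{-s}^2$ extends to a concave Lipschitz function on $H^{-s}$. Its supergradient of least norm is bounded and Borel. So there is a bounded Borel map $\varphi:\mathcal P\to H^s$ such that
$$F(m')-F(m)\le\int\varphi(m)\,d(m'-m)+\frac A2\|m'-m\|_{-s}^2.\tag{4.4}$$
The right side equals
$$\max_{f\in H^s}\Big\{\int f\,d(m'-m)-\frac1{2A}\|f-\varphi(m)\|_s^2\Big\},$$
and the maximizer is bounded in $H^s\subset W^{1,\infty}$, uniformly in $m,m'$.

Put $\hat f_t=\varphi(\mu_t)$, and use only the Lipschitz bound for $G$. For $R$ large, applying (2.8) to each realization of $\mu$ gives
$$U\le\Phi(\mu)+\sup_{w\in\mathcal W}\Big\{\ell(w)-\langle w,\mu\rangle-\frac1{2A}\int_0^T\|f-\hat f\|_s^2dt\Big\}.$$
Apply (2.5) and Proposition 4.1 with $\Lambda_j=(1+\sqrt{2AC_1})\kappa_j$. The penalty in the proposition is then at most $\frac N{2A}\int\|f-\hat f\|_s^2dt$. With $K=N^{1/(2s+d+4)}$ we have $\mathcal N\le CK^{d+2}$. Therefore
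$$U-V^N\le CK^{d+2}/N=CN^{-\gamma}.$$

### 4.2 Upper bound in Theorem 3

Put $\Lambda_j=K^{s+1}\kappa_j^{(1-s)/2}$ for all $j\ge1$. Then $\Lambda_j\ge\kappa_j$ on $\mathcal L$, and $N\kappa_j/\Lambda_j^2=\lambda\kappa_j^s$. Choose $K$ as follows; the last column comes from counting lattice points.

| Case | $K$ | Bound on $\sum_{j\in\mathcal L}\Lambda_j$ |
|---|---|---|
| $s<d+1$ | $N^{1/(2s+d+4)}$ | $CK^{d+2}$ |
| $s=d+1$ | $(N/\log N)^{1/(3s+3)}$ | $CK^{s+1}\log N$ |
| $s>d+1$ | $N^{1/(3s+3)}$ | $CK^{s+1}$ |

In every case,
$$\lambda\ge1,\qquad\mathcal N\le CNr_N.\tag{4.5}$$
By (2.7) and (2.8),
$$U\le\Phi(\mu)+\sup_{w\in\mathcal W}\{\ell(w)-\langle w,\mu\rangle\}.$$
Apply (2.5) and Proposition 4.1 with $\hat f=0$. The penalty is at most $C_1R^2\lambda$, so $U-V^N\le Cr_N$.

## 5. Lower bounds on $\mathcal D_N$ in Theorems 2 and 3

Let $\bar m=m^w$ be a minimizer of $I+\Phi$, as in (MP).

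In Theorem 2, independent particles suffice, as in [8]. By (4.4) and its analogue for $G$,
$$V^N\le I(\bar m)+\mathbb E^w\Phi(\mu)\le U+C\,\mathbb E^w\|\mu-\bar m\|_*^2\le U+C/N.$$
This completes the proof of Theorem 2.

For Theorem 3 the particles must cooperate to reduce their fluctuations. The next lemma bounds the cost of doing so.

**Lemma 5.1.** *Let $\zeta_1,\dots,\zeta_N$ be independent centred random vectors in $\ell^2$, with $|\zeta_i|\le1$. For $\lambda\ge1$,*
$$-\log\mathbb E\exp\Big(-\Big|\sum_i\zeta_i\Big|\Big)\le\frac\lambda2+2e\sum_k\log\Big(1+\frac1\lambda\sum_i\mathbb E\zeta_{i,k}^2\Big).$$

*Proof.* By dominated convergence we may work in finite dimension. Let $\Sigma_i$ be the covariance of $\zeta_i$. For $0\le i\le N$, put
$$P_i=\lambda I+\frac12\sum_{l>i}\Sigma_l,\qquad\phi_i(x)=\max_{|\theta|\le1}\Big\{\theta\cdot x-\frac12\theta^\top P_i\theta\Big\}.$$
Then $\phi_0(0)=0$ and $|x|\le\phi_N(x)+\lambda/2$.

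Fix $i\ge1$ and $x$, and let $\theta$ be the maximizer. Strong concavity gives
$$\phi_i(x+\zeta_i)\le\phi_i(x)+Y+Z,\qquad Y=\theta\cdot\zeta_i,\quad Z=\tfrac12\zeta_i^\top P_i^{-1}\zeta_i.$$
The variable $Y$ is centred and $|Y|\le1$. Since $e^{-y}\ge1-y+y^2/3$ on $[-1,1]$,
$$\log\mathbb Ee^{-Y}\ge\tfrac14\theta^\top\Sigma_i\theta\ge0.$$
The density $e^{-Y}/\mathbb Ee^{-Y}$ is at most $e$. Jensen's inequality under this density gives $\mathbb Ee^{-Y-Z}\ge\mathbb Ee^{-Y}\exp(-e\,\mathbb EZ)$. Also $\phi_i(x)-\frac14\theta^\top\Sigma_i\theta\le\phi_{i-1}(x)$. Therefore
$$-\log\mathbb Ee^{-\phi_i(x+\zeta_i)}\le\phi_{i-1}(x)+\frac e2\operatorname{tr}(P_i^{-1}\Sigma_i).$$

The eigenvalues of $P_i^{-1}\Sigma_i$ lie in $[0,1]$, so
$$\operatorname{tr}(P_i^{-1}\Sigma_i)\le4(\log\det P_{i-1}-\log\det P_i).$$
Iterating from $i=N$ down to $i=1$ bounds the left side of the lemma by $\lambda/2+2e\log\det(P_0/\lambda)$. Hadamard's determinant inequality finishes the proof. ∎

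Choose a constant $b$ with $\|m-m'\|_*\le b$ on $\mathcal M$. Consider controls of the form $\alpha^i=a^w(t,X^i)+\sqrt2v^i$. Use (2.4), the upper bound in (2.2), and the identity $\ell(w)=I(\bar m)+\langle w,\bar m\rangle$. Since $\Phi-\langle w,\cdot\rangle$ is Lipschitz for $\|\cdot\|_*$, we obtain
$$V^N-U\le\frac CN\inf_v\mathbb E\Big[\frac12\sum_i\int_0^T|v^i|^2dt+\frac Nb\|\mu-\bar m\|_*\Big].$$

The Boué–Dupuis formula [2] states that, for bounded Borel $h$,
$$-\log\mathbb Ee^{-h(W)}=\inf_v\mathbb E\Big[\frac12\int_0^T|v|^2dt+h\Big(W+\int_0^\cdot v\,dt\Big)\Big],$$
where the infimum may be taken over bounded progressively measurable $v$. Apply it to $N\|\mu-\bar m\|_*/b$, viewed as a function of $W$ through the strong solution map for the drift $a^w$. This gives
$$V^N-U\le-\frac CN\log\mathbb E^w\exp\Big(-\Big|\sum_i\zeta_i\Big|\Big),\qquad\zeta_{i,k}=\frac{\langle w_k,\delta_{X^i}\rangle-\mathbb E^w\langle w_k,\delta_{X^i}\rangle}b.$$
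Here $|\zeta_i|\le1$, and $\mathbb E^w\zeta_{i,k}^2\le C\rho_k$ by Lemma 2.1.

Take $K,\lambda,\Lambda_j$ as in Section 4.2. The spatial mode $j$ contributes to $\sum_k\log(1+N\rho_k/\lambda)$ the amount
$$\log\Big(1+\frac{\Lambda_j^2}{\kappa_j}\Big)+\sum_{l\ge0}\log\Big(1+\frac{\Lambda_j^2}{(\kappa_j+l)^2}\Big)\le C\min\Big\{\Lambda_j,\frac{\Lambda_j^2}{\kappa_j}\Big\}.$$
We used $\int_0^\infty\log(1+\Lambda^2/y^2)\,dy=\pi\Lambda$ and $\log(1+y)\le y$. Moreover, $\sum_{\kappa_j>K^2}\Lambda_j^2/\kappa_j\le CK^{d+2}$. Lemma 5.1 and (4.5) now give
$$V^N-U\le C\mathcal N/N\le Cr_N.$$
This completes the proof of Theorem 3. ∎

## 6. Proof of Theorem 4

Throughout this section, $H=|p|^2/2$ and $N$ is large.

### 6.1 The rate $(\log N)/N$

Let $\mathbf e(x)=(\cos2\pi x_1,\sin2\pi x_1)$, and take
$$F=0,\qquad G(m)=-A\Big|\int\mathbf e\,dm\Big|^2,\qquad x^i=(i/N,0,\dots,0).$$
For $\theta\in\mathbb R^2$, define
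$$\Psi(\theta)=\frac{|\theta|^2}A-\frac2N\sum_i\log\mathbb E\exp\big(\theta\cdot\mathbf e(x^i+\sqrt2W^i_T)\big).$$
We have $-A|z|^2=\min_\theta\{|\theta|^2/A-2\theta\cdot z\}$. Together with (2.3) and the Cole–Hopf formula, this gives the first identity below. The Cole–Hopf formula for $V^N$ and a Gaussian integral give the second:
$$U(0,m_{\mathbf x})=\min\Psi,\qquad e^{-NV^N(0,\mathbf x)/2}=\frac N{2\pi A}\int_{\mathbb R^2}e^{-N\Psi(\theta)/2}d\theta.$$

The heat kernel at time $T$ is bounded below, so
$$|\theta|^2/A-2|\theta|\le\Psi(\theta)\le|\theta|^2/A-|\theta|+C_T.$$
Fix $A$ so large that $\min\Psi\le-1$. A minimizer then satisfies $1/2\le|\theta^*|\le2A$.

The function $\Psi$ is invariant under rotation by $2\pi/N$, and $D^2\Psi\le(2/A)I$. Hence $\Psi\le\min\Psi+C/N$ within distance $N^{-1/2}$ of the circle $|\theta|=|\theta^*|$. This annulus has area at least $cN^{-1/2}$. Therefore $e^{N\mathcal D_N(0,\mathbf x)/2}\ge c\sqrt N$, that is,
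$$\mathcal D_N(0,\mathbf x)\ge\frac{\log N-C}N.$$

### 6.2 Well-distributed initial points

The uniform measure on the regular grid with $n^d$ points is within $Cn^{-s}$ of Lebesgue measure in $H^{-s}$. Expand $N$ in base $2^d$ and superpose the corresponding dyadic grids. This gives a configuration $\mathbf x$ with
$$\|m_{\mathbf x}-\mathrm{Leb}\|_{-s}\le CN^{-\min(1,s/d)}\log N=o(N^{-\gamma}).\tag{6.1}$$
The last step holds because $s(2s+d+4)-d(2s+2)=(2s-d)(s+2)>0$. We use this $\mathbf x$ in both remaining examples.

### 6.3 The rate $N^{-\gamma}$

Let $s>d/2$ and $s\ge1$. Put $\mathcal V=\{v:\|v\|_{s+2}\le1,\ \|D^3v\|_\infty\le1\}$, and take
$$G=0,\qquad F(m)=\inf_{v\in\mathcal V}\int f_v\,dm,\qquad f_v=-\Delta v+\tfrac12|Dv|^2.$$
The functions $f_v$ are bounded in $H^s\cap W^{1,\infty}$. So $F$ is concave, nonpositive and $\mathsf d_s$-Lipschitz. It is admissible in Theorem 3, and in Theorem 2 when $s>d/2+1$.

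*The mean field value.* By (MP), an optimal flow from $\mathrm{Leb}$ has a bounded drift $a$. It therefore has a positive continuous density $m\in L^2(0,T;H^1)$. Let $J_t=\int|Dm_t|^2/m_t\,dx$. Integration by parts and Young's inequality give
$$F(m_t)\ge-\tfrac12J_t,\qquad\frac d{dt}\int m_t\log m_t\,dx\le\frac12\int|a|^2dm_t-\frac12J_t.$$
Hence $U(0,\mathrm{Leb})\ge\int m_T\log m_T\,dx\ge0$.

Next, $U(0,m_0)=\inf_w\int u^w(0)\,dm_0$, where $w=(f_{v(t)},0)$ and $v(\cdot)$ ranges over piecewise constant paths in $\mathcal V$. By (2.6), $U(0,\cdot)$ is Lipschitz in $H^{-s}$. So (6.1) gives
$$U(0,m_{\mathbf x})\ge-o(N^{-\gamma}).$$

*The particle value.* Use the zero control. Let $K=\lfloor N^{1/(2s+d+4)}\rfloor$, and fix a nonzero $\varphi\in C_c^\infty((0,1)^d)$. For signs $\epsilon_z$, consider
$$v(x)=h\sum_{z\in\{0,\dots,K-1\}^d}\epsilon_z\,\varphi(Kx-z),\qquad h=\delta K^{d/2}N^{-1/2}.$$
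Since $hK^{s+2}\le\delta$, these functions lie in $\mathcal V$ for small fixed $\delta$. Optimizing the signs gives
$$F(\mu_t)\le-hK^2\sum_z|Y_z|+Ch^2K^2,\qquad Y_z=\frac1N\sum_i(\Delta\varphi)(KX^i_t-z).$$

For $t\ge T/2$, the $X^i_t$ are independent, with densities bounded above and below. So $\operatorname{Var}Y_z\asymp(NK^d)^{-1}$. Since $K^d\le N$, the fourth central moment of $Y_z$ is at most $C(NK^d)^{-2}$. By Hölder's inequality,
$$\mathbb E|Y_z|\ge\tfrac12\mathbb E|Y_z-\mathbb EY_z|\ge c(NK^d)^{-1/2}.$$
Thus $\mathbb EF(\mu_t)\le(-c\delta+C\delta^2)K^{d+2}/N$ for $t\ge T/2$. Taking $\delta$ small, we get $V^N(0,\mathbf x)\le-cN^{-\gamma}$. Hence $\mathcal D_N(0,\mathbf x)\ge cN^{-\gamma}$.

### 6.4 The case $s\ge d+1$ of Theorem 3

Take $F=G=\varrho$, where $\varrho(m)=\|m-\mathrm{Leb}\|_{-s}$. The zero control and (6.1) give $U(0,m_{\mathbf x})\le C(\log N)/N$. We show that $V^N(0,\mathbf x)\ge cr_N$.

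Let $K=N^{1/(4s+4)}$, define $\mathcal L$ as before, and put
$$\varepsilon=\Big(\frac1N\sum_{j\in\mathcal L}\kappa_j^{(1-s)/2}\Big)^{2/3}\asymp r_N.$$
Define
$$\phi(m)=\max\Big\{\int\chi\,dm-\frac{\sqrt\varepsilon}2\|\chi\|_{(s+1)/2}^2:\ \chi\in\operatorname{span}(e_j)_{j\in\mathcal L},\ \|D\chi\|_{L^2}^2\le\varepsilon\Big\}.$$
This is a convex $C^{1,1}$ function of the coordinates $z_j=\int e_j\,dm$, and its gradient is the maximizer $\chi$. We have $\|\chi\|_{s+2}\le K^{s+1}\sqrt\varepsilon=o(1)$. Since $H^s$ is an algebra, uniformly in $m$,
$$0\le\phi\le o(1)\varrho,\qquad\Big|\int\Delta\chi\,dm\Big|\le o(1)\varrho,\qquad\int|D\chi|^2dm\le\varepsilon+o(1)\varrho.$$

On the set $\{\varrho<\varepsilon\}$ the constraint is inactive, and
$$\phi=\frac1{2\sqrt\varepsilon}\sum_{j\in\mathcal L}\kappa_j^{-(s+1)/2}z_j^2.$$
The squared gradients of a sine–cosine pair of basis functions sum to $2\kappa_j$. Using this on $\{\varrho<\varepsilon\}$ and convexity elsewhere, we obtain, for almost every $\mathbf y\in(\mathbb T^d)^N$,
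$$\sum_i\Delta_{y^i}\phi(m_{\mathbf y})\ge\int\Delta\chi\,dm_{\mathbf y}+\varepsilon\mathbf 1_{\{\varrho<\varepsilon\}}.$$
So $\psi(t,\mathbf y)=\phi(m_{\mathbf y})+\varepsilon(T-t)/4$ satisfies $\psi(T,\cdot)\le\varrho$ and, almost everywhere,
$$-\partial_t\psi-\sum_i\Delta_{y^i}\psi+\frac N2\sum_i|D_{y^i}\psi|^2\le\frac34\varepsilon-\varepsilon\mathbf 1_{\{\varrho<\varepsilon\}}+o(1)\varrho\le\varrho.$$
The Itô–Krylov formula shows that every bounded control costs at least $\psi(0,\mathbf x)\ge T\varepsilon/4$. Hence $-\mathcal D_N(0,\mathbf x)\ge cr_N$. ∎
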